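\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\bC}{{\mathbf{C}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\bM}{{\mathbf{M}}}
\newcommand{\bP}{{\mathbf{P}}}
\newcommand{\bR}{{\mathbf{R}}}
\newcommand{\bS}{{\mathbf{S}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\bY}{{\mathbf{Y}}}
\newcommand{\bZ}{{\mathbf{Z}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cent}{\operatorname{C}}
\newcommand{\norm}{\operatorname{N}}
\newcommand{\Irr}{{\operatorname{Irr}}}
\newcommand{\Lie}{{\operatorname{Lie}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\un}{{\mathrm{un}}}
\newcommand{\sR}{{}^*\!R}
\newcommand{\tbG}{{\tilde\bG}}
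\newcommand{\tbL}{{\tilde\bL}}
\newcommand{\tla}{{\tilde\lambda}}
\newcommand{\tchi}{{\tilde\chi}}
\let\eps=\epsilon
\let\la=\lambda

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\newtheorem{probA}[thmA]{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Extensions of $d$-cuspidal characters]{Extensions of $d$-cuspidal
 characters\\ of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $d$-cuspidal character of a $d$-split Levi subgroup of a
finite group of Lie type extends to its inertia group in the normaliser of that
Levi subgroup. This generalises to all $d$ the theorem of Lusztig and Geck for
$d=1$. We iterate a Curtis--Schewe formula along a chain of disconnected
subgroups to show that the obstruction vanishes on abelian subgroups of the
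relative Weyl group, and conclude by means of an unramified Brauer group. As a
consequence, for non-defining primes not dividing the order of the Weyl group
extended by the Frobenius map, the Brauer correspondent of any block is Morita
equivalent to an untwisted group algebra.
\end{abstract}


\maketitle

\section{Introduction}   \label{sec:intro}

The local side of the counting conjectures for groups of Lie type is governed by
the Clifford theory of normalisers of Levi subgroups. Let $\bG$ be a connected
reductive group with a Frobenius map $F$ for an $\FF_q$-structure, let
$G:=\bG^F$ and let $d\ge1$. A Levi subgroup $\bL$ is \emph{$d$-split} if it is
the centraliser of a $d$-torus. An irreducible character $\la$ of $L:=\bL^F$ is
\emph{$d$-cuspidal} if its Lusztig restrictions to all proper $d$-split Levi
subgroups of $\bL$ vanish. Such \emph{$d$-cuspidal pairs} $(\bL,\la)$ label the
$\ell$-blocks of $G$ for most primes $\ell$ modulo which $q$ has order~$d$
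\cite{BMM93,CE99}. Write $\norm_G(\bL,\la)$ for the stabiliser of the pair and
$$W_G(\bL,\la):=\norm_G(\bL,\la)/L$$
for its \emph{relative Weyl group}. The characters of $\norm_G(\bL)$ above $\la$
correspond to the projective characters of $W_G(\bL,\la)$ for a certain
2-cocycle. One expects this cocycle to be trivial:

\begin{probA}   \label{prob}
 Let $(\bL,\la)$ be a $d$-cuspidal pair of a finite group of Lie type $G$. Does
 $\la$ extend to $\norm_G(\bL,\la)$?
\end{probA}

For $d=1$ the answer is positive, by Lusztig \cite[Thm~8.6]{Lu84} for groups
with connected centre and by Geck \cite{Ge93} in general. Both use the
endomorphism algebra of a Harish-Chandra induced module.

For $d>1$ the problem has been attacked one type at a time. Sp\"ath
\cite{Sp09,Sp10} proved extendibility, even for all characters, when $\bG$ is
simply connected and $\bL$ is the centraliser of a Sylow $d$-torus. This is an
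ingredient of the proof of the McKay conjecture \cite{CS24}. Further $d$-split
Levi subgroups were treated by Brough and Sp\"ath in type $A$ \cite{BS20} and by
Brough in type $C$ \cite{Br22}. For unipotent $\la$ see Ruhstorfer, Schaeffer
Fry, Sp\"ath and Taylor \cite{RSST}. Extension properties of this kind enter as
hypotheses in Rossi's approach to Dade's conjecture \cite{Ro22} and in the work
of Feng, Malle and Zhang on weights \cite{FMZ}. To our knowledge
Problem~\ref{prob} has remained open in general, in particular for
non-unipotent characters in type $D$ and in exceptional types.
\smallskip

Here we solve it for all types, all isogeny types and all $q$ and $d$:

\begin{thmA}   \label{thm:main}
 Let $\bG$ be a connected reductive group with simple derived subgroup and with
 Frobenius map $F$, and let $d\ge1$. Then for every $d$-cuspidal pair
 $(\bL,\la)$ of $(\bG,F)$ the character $\la$ extends to $\norm_G(\bL,\la)$.
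\end{thmA}

Thus, by the theorems of Clifford and Gallagher, the irreducible characters of
$\norm_G(\bL)$ above $\la$ are parametrised by $\Irr(W_G(\bL,\la))$. The proof
applies to a weaker notion of cuspidality, see Theorem~\ref{thm:weak}.
\smallskip

The result has the following consequence for blocks. Let $\hat W$ be the Weyl
group of $\bG$ extended by the automorphism induced by $F$. Let $\cO$ be a
sufficiently large complete discrete valuation ring of characteristic~$0$ with
algebraically closed residue field of characteristic~$\ell$.

\begin{thmA}   \label{thm:blocks}
 Let $\bG$ and $F$ be as in Theorem~\ref{thm:main} and let $\ell$ be a prime not
 dividing $q|\hat W|$. Let $B$ be a block of $\cO G$ with defect group $D$ and
 inertial quotient $E$. Then the Brauer correspondent of $B$ in $\norm_G(D)$ is
 Morita equivalent to $\cO[D\rtimes E]$.
\end{thmA}

That is, the K\"ulshammer--Puig class of $B$ is trivial, so no cocycle occurs on
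the local side of Brou\'e's conjecture for these blocks. We do not address
whether the extensions in Theorem~\ref{thm:main} can be chosen equivariantly
under outer automorphisms of $G$, as the inductive conditions require.
\medskip

Our starting point is Malle's recent work on the subnormaliser conjecture
\cite{Ma26}. He compares $G$ with a disconnected subgroup having the same
relative Weyl group by evaluating characters at $\ell$-singular elements through
the Curtis--Schewe formula. He also obtains $\ell$-elements with prescribed
centraliser by passing to a power of $F$ with a large Zsigmondy prime
\cite[Rem.~2.2]{Ma26}. We use both ideas, but apply the formula repeatedly. In
this way Theorem~\ref{thm:abelian} shows that, for large $\ell$, a Lusztig
restriction to $\bL$ extends as a virtual character over every abelian subgroup
of the relative Weyl group. As in the arguments of Lusztig and Geck, one then
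needs constituents of multiplicity one. These are found in
Section~\ref{subsec:one}, relying on the known $d$-Harish-Chandra theory of
unipotent characters. The passage from abelian subgroups to the whole group uses
a theorem of Bogomolov. In Section~\ref{subsec:descent} we return to the
original field by the Glauberman correspondence, as Hartley and Turull
\cite{HT94} did for character degrees, using Geck's congruence for Green
functions \cite{Ge20}. A base change of the same kind was recently employed by
Cotner \cite{Co26} to prove the Mackey formula. Theorem~\ref{thm:blocks} is
derived in Section~\ref{subsec:blocks}.

\section{Lusztig restriction to disconnected subgroups}   \label{sec:restr}

In this section $\bG$ is an arbitrary connected reductive group in
characteristic~$p$, with Frobenius map $F$ for an $\FF_q$-structure. We control
the obstruction to extending a character on the abelian subgroups of its
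relative Weyl group.

\subsection{Large primes}   \label{subsec:setting}

We refer to \cite{DM91,GM20} for Deligne--Lusztig theory. Groups of $F$-fixed
points are denoted by the corresponding light letters, and $\bS_d$ is the Sylow
$d$-torus of an $F$-stable torus $\bS$. On the character lattice of an
$F$-stable maximal torus, $F$ acts as $q\phi$ with $\phi$ of finite order. We set
$\hat W:=W\langle\phi\rangle$, where $W$ is the Weyl group.

Let $\ell$ be a prime not dividing $q|\hat W|$ and let $d$ be the order of $q$
modulo~$\ell$. The following is well known, see \cite[\S5]{BMM93} and
\cite[\S13.2]{CE04}.
\begin{enumerate}
 \item[(L1)] Sylow $\ell$-subgroups of $G$ are abelian. If $\bS\le\bG$ is an
  $F$-stable torus, then $|S|_\ell=|\bS_d^F|_\ell$.
 \item[(L2)] The centraliser in $\bG$ of any $\ell$-subgroup of $G$ is a
  $d$-split Levi subgroup.
 \item[(L3)] If $\bL$ is $d$-split, then the Sylow $\ell$-subgroup
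  $\bZ(\bL)^F_\ell$ of $\bZ(\bL)^F$ lies in $\bZ^\circ(\bL)$ and has centraliser
  $\bL$ in $\bG$.
\end{enumerate}
We call $\ell$ \emph{large} if $\ell\nmid q$ and $\ell>|\hat W|$. At most half of
the elements of $W$ are reflections, so $\bG$ then has fewer than $\ell/2$
positive roots. For the rest of this section $\ell$ is large and $d$ is as above.

Let $\cE(G,\ell')$ be the set of irreducible constituents of the
$R_\bT^\bG(\theta)$ with $\theta$ of order prime to~$\ell$. These characters are
trivial on $\bZ(\bG)^F_\ell$. If $G$ is normal in a finite group $H$, we say
that a virtual character of $H$ \emph{lies above} $\cE(G,\ell')$ if each of its
irreducible constituents does.

For an $F$-stable Levi subgroup $\bL$ put $W_G(\bL):=\norm_G(\bL)/L$. For
$U\le W_G(\bL)$ let $\tilde U$ be its preimage in $\norm_G(\bL)$. Any
$\la\in\Irr(L)$ determines a class $\alpha_\la\in H^2(W_G(\bL,\la),\CC^\times)$.
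For $U\le W_G(\bL,\la)$, the character $\la$ extends to $\tilde U$ if and only if
$\alpha_\la|_U=1$. Moreover, the order of $\alpha_\la|_U$ divides
$\xi(1)/\la(1)$ for all $\xi\in\Irr(\tilde U)$ above $\la$, since this is the
degree of a projective representation with class $\alpha_\la^{-1}|_U$, see
\cite[Ch.~11]{Is76}.

\subsection{A Curtis--Schewe formula}   \label{subsec:CS}

Let $\bM\le\bK$ be $F$-stable Levi subgroups of $\bG$, and let $\bP=\bR\bM$ be a
parabolic subgroup of $\bK$ with unipotent radical $\bR$. Let
$K\le H\le\norm_G(\bK)$, and let $M\le H_1\le H$ be a subgroup normalising both
$\bM$ and $\bP$. The group
$$\Delta:=\{(g,h)\in H\times H_1\mid gh^{-1}\in K\}$$
acts on $\bY:=\{y\in\bK\mid y^{-1}F(y)\in\bR\}$ by $y\mapsto gyh^{-1}$. Write
$\cL(g,h)$ for the Lefschetz number of $(g,h)$ on $\bY$. For a virtual character
$\Psi$ of $H$ define
$$\Psi^\flat(h):=\frac1{|K|}\sum_{g\in Kh}\cL(g,h)\,\Psi(g)\qquad(h\in H_1).$$
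This is a form of Lusztig restriction for disconnected groups, and part~(c)
below is a case of the character formula of Digne and Michel \cite{DM94}. We
include the short proof.

\begin{lem}   \label{lem:CS}
 \begin{enumerate}[\rm(a)]
  \item $\Psi^\flat$ is a virtual character of $H_1$, and
   $\Psi^\flat|_M=\sR_{\bM\subset\bP}^\bK(\Psi|_K)$.
  \item If $\Psi$ lies above $\cE(K,\ell')$, then $\Psi^\flat$ lies above
   $\cE(M,\ell')$.
  \item If the semisimple part of $h\in H_1$ fixes no non-zero vector of
   $\Lie(\bR)$, then $\Psi^\flat(h)=\Psi(h)$.
 \end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\Psi$ is irreducible. As $\Delta/(K\times1)\cong H_1$, the
spaces $(H_c^j(\bY)\otimes\Psi)^K$ are $H_1$-modules, and $\Psi^\flat$ is the
alternating sum of their characters. This gives~(a).

Let $\nu\in\Irr(M)$ occur in one of these modules. Then $\bar\kappa\otimes\nu$
occurs in $H_c^j(\bY)$ for some $\kappa\in\cE(K,\ell')$. Choose an $F$-stable
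maximal torus $\bT\le\bM$ and $\theta\in\Irr(T)$ such that $\bar\nu\otimes\theta$
occurs in the cohomology of a Deligne--Lusztig variety $\bY'$ for $(\bM,\bT)$.
By the K\"unneth formula, $\bar\kappa\otimes\theta$ occurs in the cohomology of
$\bY\times_M\bY'$, which is a Deligne--Lusztig variety for $(\bK,\bT)$. The
disjointness theorem \cite[Thm~6.2]{DL76} applies to individual cohomology
groups. It shows that $\theta$ has order prime to~$\ell$, and then that
$\nu\in\cE(M,\ell')$. This proves~(b).

For (c) let $g=su$ and $h=tv$ be the Jordan decompositions. By
\cite[Thm~3.2]{DL76}, $\cL(g,h)$ is the Lefschetz number of $(u,v)$ on the set of
$y\in\bY$ with $yty^{-1}=s$. For such $y$ the element $y^{-1}F(y)$ lies in
$\cent_\bR(t)$. This group is connected, and its Lie algebra is the fixed space
of $t$ on $\Lie(\bR)$ \cite[9.1, 9.3]{Bor}, so it is trivial. Thus $y\in K$, and
$$\cL(g,h)=|\{y\in K\mid yhy^{-1}=g\}|.$$
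Since $\Psi$ is a class function on $H$, the claim follows.
\end{proof}

For large primes this formula determines all values of $\Psi^\flat$:

\begin{prop}   \label{prop:major}
 Assume that $D_0\le M$ is an $\ell$-subgroup centralised by $H_1$ with
 $\cent_\bK(D_0)=\bM$, and that $\Psi$ lies above $\cE(K,\ell')$. Then for every
 $h\in H_1$ we have
 $$\Psi^\flat(h)=\Psi(xh)\qquad\text{for more than half of all $x\in D_0$}.$$
 In particular, $\Psi^\flat$ does not depend on $\bP$, and it is invariant under
 all elements of $H$ that normalise $H_1$ and $D_0$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:CS}(b), $D_0$ lies in the kernel of all constituents of
$\Psi^\flat$. So $\Psi^\flat(h)=\Psi^\flat(xh)$ for all $x\in D_0$. Let $t$ be
the semisimple part of $h$, so that $xt$ is the semisimple part of $xh$. The
abelian $p'$-group $\langle D_0,t\rangle$ acts on $\Lie(\bR)$ through fewer than
$\ell/2$ linear characters $\beta$. None of them is trivial on $D_0$, as
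$\cent_\bK(D_0)=\bM$. Hence each equation $\beta(xt)=1$ has at most $|D_0|/\ell$
solutions $x\in D_0$. So Lemma~\ref{lem:CS}(c) applies to $xh$ for more than half
of all $x$. Thus $\Psi^\flat(h)$ is the value taken by $\Psi$ on the majority of
the coset $D_0h$, which implies the last assertion.
\end{proof}

\begin{rem}   \label{rem:indep}
Let $\bL$ be $d$-split and $\chi\in\cE(G,\ell')$. Take $\bK=\bG$, $\bM=\bL$,
$H_1=L$ and $D_0=\bZ(\bL)^F_\ell$ in Proposition~\ref{prop:major}. It shows that
$\sR_\bL^\bG(\chi)$ is independent of the parabolic subgroup and is
$\norm_G(\bL)$-invariant.
\end{rem}

\subsection{Abelian subgroups of relative Weyl groups}   \label{subsec:abelian}

The following result needs no cuspidality assumption.

\begin{thm}   \label{thm:abelian}
 Let $\ell$ be large, $\bL$ a $d$-split Levi subgroup, $U\le W_G(\bL)$ an abelian
 subgroup and $\chi\in\cE(G,\ell')$. Then $\sR_\bL^\bG(\chi)$ is the restriction
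 of a virtual character of $\tilde U$. Consequently, if $U$ fixes
 $\la\in\Irr(L)$, then the order of $\alpha_\la|_U$ divides
 $\langle\chi,R_\bL^\bG(\la)\rangle$.
\end{thm}

\begin{proof}
The abelian $\ell'$-group $U$ acts on $D:=\bZ(\bL)^F_\ell$. The ring $\ZZ_\ell U$
is a product of integral domains, in each of which $U$ has cyclic image. So
$D=D_1\times\cdots\times D_n$ with $U$-stable subgroups $D_i$ such that $U/U_i$
is cyclic, where $U_i:=\cent_U(D_i)$. Put $\bM_i:=\cent_\bG(D_1\cdots D_i)$. By
(L2) and (L3),
$$\bG=\bM_0\ge\bM_1\ge\cdots\ge\bM_n=\bL$$
is a chain of $d$-split Levi subgroups, all normalised by $\tilde U$. We construct
virtual characters $\Psi_i$ of $M_i\tilde U$ that lie above $\cE(M_i,\ell')$ and
restrict to $\sR_{\bM_i}^\bG(\chi)$ on $M_i$. We start with $\Psi_0:=\chi$.

Assume that $\Psi_{i-1}$ has been found, and set $\bK:=\bM_{i-1}$ and
$\bM:=\bM_i$. The group $\tilde U_i$ acts on the torus $\bZ^\circ(\bM)$ through
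$U_i$. Let $\bS$ be the image of the endomorphism $t\mapsto\prod_{u\in U_i}t^u$
of this torus. Then $\bS$ is a torus centralised by $\tilde U_i$. It contains
$D_i$, because $D_i\le\bZ^\circ(\bM)$ by (L3) and $\ell\nmid|U_i|$. Hence
$\cent_\bK(\bS)=\bM$. A sufficiently general cocharacter of $\bS$ therefore
defines a parabolic subgroup $\bP$ of $\bK$ with Levi complement $\bM$ that is
normalised by~$\tilde U_i$.

We apply Section~\ref{subsec:CS} with $H:=K\tilde U$, $H_1:=M\tilde U_i$ and
$D_0:=D_i$. By Lemma~\ref{lem:CS}, the virtual character $\Psi_{i-1}^\flat$ of
$H_1$ lies above $\cE(M,\ell')$ and restricts to $\sR_\bM^\bG(\chi)$ on $M$. By
Proposition~\ref{prop:major} it is invariant under $M\tilde U$, so it is an
integral combination of $M\tilde U$-orbit sums of irreducible characters. Now
$M\tilde U/H_1$ is a quotient of $U/U_i$ and hence cyclic. So each orbit sum is
the restriction of an irreducible character of $M\tilde U$
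\cite[Cor.~11.22]{Is76}. The corresponding combination of these characters is
the required~$\Psi_i$.

The virtual character $\Psi_n$ of $\tilde U$ proves the first assertion. If $U$
fixes $\la$, then the multiplicity of $\la$ in $\Psi_n|_L$ is an integral
combination of the numbers $\xi(1)/\la(1)$ with $\xi\in\Irr(\tilde U)$
above~$\la$. This proves the second.
\end{proof}

In general a cohomology class is not detected on abelian subgroups. For the
groups that we will meet it is:

\begin{lem}   \label{lem:bog}
 Let $\Gamma\le\GL(V)$ be a finite group, where $V$ is a finite-dimensional
 complex vector space. Assume that $\Gamma$ has a normal subgroup $\Gamma^\circ$
 generated by reflections with $\Gamma/\Gamma^\circ$ abelian. If
 $\alpha\in H^2(\Gamma,\CC^\times)$ restricts trivially to all abelian subgroups
 of $\Gamma$, then $\alpha=1$.
\end{lem}

\begin{proof}
By Bogomolov \cite[Thm~3.1]{Bo88}, the classes with this property form a group
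isomorphic to the unramified Brauer group of the field $\CC(V)^\Gamma$. That group
is trivial if the field is purely transcendental over $\CC$ \cite{Sa84}. By the
Chevalley--Shephard--Todd theorem, $\CC[V]^{\Gamma^\circ}$ is a polynomial ring.
Since $\Gamma/\Gamma^\circ$ is abelian, its free generators $f_1,\ldots,f_m$ can
be chosen to be eigenvectors for $\Gamma$. As in Fischer's classical argument,
$\CC(V)^\Gamma$ is then generated by the invariant Laurent monomials in
the~$f_i$. These form a free abelian group, and a basis of it is a generating
transcendence basis.
\end{proof}

\section{The extension theorem}   \label{sec:ext}

We now prove Theorems~\ref{thm:main} and~\ref{thm:blocks}. From here on
$[\bG,\bG]$ is simple.

\subsection{Constituents of multiplicity one}   \label{subsec:one}

Let $\ell$ be large, $d$ the order of $q$ modulo~$\ell$ and $\bL$ a $d$-split
Levi subgroup. Put $N:=\norm_G(\bL)$. Let $\la\in\cE(L,\ell')$ be of
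\emph{central $\ell$-defect}, that is, $\la(1)_\ell=|L:\bZ(\bL)^F|_\ell$.

Choose a regular embedding $\bG\le\tbG$ with the same group $\hat W$
\cite[\S1.7]{GM20}, where $\tbG=\bG$ if $\bZ(\bG)$ is connected. Set
$\tbL:=\bL\bZ(\tbG)$ and let $\tbL^*\le\tbG^*$ be the dual groups. We identify
$W_G(\bL)$ with $W_{\tilde G}(\tbL)$ and with $W_{\tilde G^*}(\tbL^*)$. There is a
semisimple $\ell'$-element $s\in\tilde L^*$ and a character $\tla$ above $\la$ in
the Lusztig series $\cE(\tilde L,s)$. It is again of central $\ell$-defect. The
groups
$$\bC:=\cent_{\tbG^*}(s)\qquad\text{and}\qquad\bM:=\cent_{\tbL^*}(s)$$
are connected.

Let $J_s$ be the Jordan decomposition of Digne and Michel \cite[Thm~7.1]{DM90}.
It maps $\cE(\tilde G,s)$ bijectively to the unipotent characters of $C$, and
$\cE(\tilde L,s)$ to those of~$M$. It has the following properties, of which the
first two hold likewise for $\tbL$.
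\begin{enumerate}
 \item[(J1)] $\langle\chi,R_\bT^\tbG(s)\rangle
  =\pm\langle J_s\chi,R_{\bT^*}^\bC(1)\rangle$ for all $F$-stable maximal tori
  $\bT^*\le\bC$, with a sign independent of $\bT^*$ and $\chi$. Also
  $\chi(1)=|\tilde G^*:C|_{p'}\,(J_s\chi)(1)$.
 \item[(J2)] $J_{sz}(\chi\hat z)=J_s(\chi)$, where $\hat z$ is the linear
  character attached to $z\in\bZ(\tbG^*)^F$.
 \item[(J3)] If $n\in\norm_{\tilde G^*}(\tbL^*)$ represents $w\in W_G(\bL)$, then
  $J_{nsn^{-1}}({}^w\nu)={}^nJ_s(\nu)$ for all $\nu\in\cE(\tilde L,s)$
  \cite[Thm~3.1]{CS13}.
\end{enumerate}

Put $\mu:=J_s(\tla)$. By (J1) we have
$|M|_\ell/\mu(1)_\ell=|\bZ^\circ(\tbL^*)^F|_\ell$. On the other hand $\mu(1)$
divides $|M:\bZ(\bM)^F|$, and $\bZ^\circ(\tbL^*)\le\bZ^\circ(\bM)$. It follows
that $\mu$ has central $\ell$-defect and, by (L1), that
\begin{equation}   \label{eq:tori}
  \bZ^\circ(\bM)_d=\bZ^\circ(\tbL^*)_d.
\end{equation}
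So $\bM$ is $d$-split in $\bC$ and $\norm_\bC(\bM)=\norm_\bC(\tbL^*)$. Unipotent
characters of central $\ell$-defect are $d$-cuspidal \cite[Props~2.4
and~2.9]{BMM93}, so $(\bM,\mu)$ is a unipotent $d$-cuspidal pair of $\bC$. By
(J3),
\begin{equation}   \label{eq:weyl}
  W_{\tilde G}(\tbL,\tla)=W_C(\bM,\mu).
\end{equation}

Tensor the cocharacter lattice of the torus~\eqref{eq:tori} with $\CC$, and let
$V$ be the eigenspace of $F/q$ on it for a fixed primitive $d$th root of unity.
An element of $W_G(\bL)$ that is trivial on $V$ is trivial on all Galois
conjugates of $V$, and so centralises this torus. Thus $W_G(\bL)$ acts faithfully
on $V$.

For a unipotent character $\nu$ of $M$ let $\sigma(\nu)$ be the sum of its
distinct $\norm_C(\bM)$-conjugates. We need two facts from the $d$-Harish-Chandra
theory of unipotent characters.
\begin{enumerate}
 \item[(B1)] $W_C(\bM,\mu)$ is generated by reflections of $V$, see
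  \cite[\S3]{BMM93} and \cite[\S4.6]{GM20}.
 \item[(B2)] There is a unipotent character $\rho$ of $C$ with
  $\sR_\bM^\bC(\rho)=\pm\sigma(\mu)$ and
  $|C|_\ell/\rho(1)_\ell=|\bZ(\bM)^F|_\ell$. It is fixed by all automorphisms of
  $\bC$ that commute with $F$ and stabilise $(\bM,\mu)$.
\end{enumerate}
In (B2), $\rho$ is the character labelled by the trivial character of
$W_C(\bM,\mu)$. The first two properties follow from \cite[Thms~3.2
and~5.24]{BMM93}, and the last from the equivariance of this labelling
\cite[Thm~3.4]{CS13}.

We want to transfer (B2) to $\tilde G$ without assuming that Jordan decomposition
commutes with Lusztig restriction. This is the purpose of the next two lemmas.
Write $f^\un$ for the uniform projection of a class function $f$, and recall that
$f^\un(1)=f(1)$.

\begin{lem}   \label{lem:twins}
 Assume that all simple components of $\bM$ are of type $A$, $B$, $C$ or $D$. If
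 $\nu$ is a unipotent character of $M$ and $m\in\ZZ$ satisfies
 $m\,\sigma(\nu)^\un=\pm\sigma(\mu)^\un$, then $\sigma(\nu)=\sigma(\mu)$ and
 $m=\pm1$.
\end{lem}

\begin{proof}
Unipotent characters of $M$ are tensor products over the $F$-orbits of simple
components, compatibly with uniform projection. In type $A$ all of them are
uniform. For a factor of type $B$, $C$ or $D$, twisted or not, the following
holds.
\begin{enumerate}[\rm(i)]
 \item A unipotent character that is moved by an automorphism of the algebraic
  group is uniform.
 \item Two unipotent characters with proportional uniform projections are equal.
\end{enumerate}
Indeed, the moved characters are listed in \cite[Thm~2.5]{Ma08}, and each forms a
family by itself. This gives~(i). For (ii) first exclude ${}^3\!D_4$. By
Lusztig's Fourier matrices \cite[Ch.~4]{Lu84}, the uniform projections of
characters in different families are orthogonal, and within one family they all
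have the same norm. As degrees are positive, proportional projections are equal.
Then the characters are equal by \cite[Prop.~6.3]{DM90}. In ${}^3\!D_4$ only one
family has more than one member. Up to a common factor, the coordinates of its
four uniform projections are the rows of a Hadamard matrix with one column
removed, and no two of these are proportional.

Each simple component of $\bC$ contains at most one component of $\bM$ not of
type~$A$. So $\norm_C(\bM)$ normalises every such component. Let $I$ be the set
of factors on which the component $\mu_i$ of $\mu$ is not uniform. By (i),
$$\sigma(\mu)=\Big(\bigotimes_{i\in I}\mu_i\Big)\otimes\tau,$$
where $\tau$ is a sum of distinct uniform irreducible characters of the remaining
factors. Define $I'$ and $\tau'$ in the same way for $\nu$. On each factor,
uniform projection preserves the span of the uniform irreducible characters and
the span of the non-uniform ones. Since $\sigma(\mu)^\un\ne0$, our equation forces
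$I=I'$. Then $\mu_i=\nu_i$ for $i\in I$ by (ii), and so $m\tau'=\pm\tau$. The claim
follows.
\end{proof}

The next argument is of the kind used by Cabanes and Enguehard \cite{CE99}.

\begin{lem}   \label{lem:orbit}
 Let $D:=\bZ(\tbL)^F_\ell$ and let $\chi\in\cE(\tilde G,\ell')$ satisfy
 $|\tilde G|_\ell/\chi(1)_\ell=|D|$. Then $\sR_\tbL^\tbG(\chi)$ is an integer
 multiple of the sum over a single $N$-orbit in $\Irr(\tilde L)$.
\end{lem}

\begin{proof}
The $\ell$-block $B$ of $\chi$ has abelian defect groups. So $\chi$ has height
zero \cite[Thm~1.1]{KM13}, and these defect groups have order $|D|$. By (L3) every
root outside $\tbL$ is non-trivial on $D$. As there are fewer than $\ell$ roots,
(L2) gives some $x\in D$ with $\cent_\tbG(x)=\tbL$. Put
$\psi:=\sR_\tbL^\tbG(\chi)$. For $\ell$-regular $y\in\tilde L$,
Lemma~\ref{lem:CS} shows that
$$\chi(xy)=\psi(xy)=\psi(y).$$

Let $c$ be a block of $\tilde L$ that does not induce to $B$. By Brauer's second
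main theorem, the $c$-component of $\psi$ vanishes on $\ell$-regular elements. It
is therefore zero, since the characters in $\cE(\tilde L,\ell')$ are linearly
independent on these elements \cite[Thm~5.1]{GH91}. So every constituent of
$\psi$ lies in a block $c$ for which $(D,c)$ is a maximal $B$-Brauer pair. These
blocks are conjugate under $\norm_{\tilde G}(D)=\tilde LN$. Each has defect group
$D$, so contains just one irreducible character that is trivial on $D$. Finally,
$\psi$ is $N$-invariant by Remark~\ref{rem:indep}.
\end{proof}

Let $X:=\Irr(\tilde G/G)$, identified with $\Irr(\tilde L/L)$ by restriction. Let
$X'$ be the subgroup of those $\xi\in X$ for which $\tla\xi$ is $N$-conjugate
to~$\tla$.

\begin{prop}   \label{prop:conn}
 Assume that all simple components of $\bM$ are of type $A$, $B$, $C$ or $D$. Then
 there is $\tchi\in\cE(\tilde G,s)$ such that $\pm\sR_\tbL^\tbG(\tchi)$ is the sum
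 of the distinct $N$-conjugates of $\tla$, and $\tchi\xi=\tchi$ for all
 $\xi\in X'$.
\end{prop}

\begin{proof}
Let $\tchi:=J_s^{-1}(\rho)$ with $\rho$ as in (B2). Let $\psi$ be the part of
$\sR_\tbL^\tbG(\tchi)$ that lies in $\ZZ\cE(\tilde L,s)$. By (J1) and the
transitivity of Lusztig induction, for all $F$-stable maximal tori $\bT^*\le\bM$
we have
$$\langle J_s\psi,R_{\bT^*}^\bM(1)\rangle=\pm\langle\tchi,R_\bT^\tbG(s)\rangle
  =\pm\langle\rho,R_{\bT^*}^\bC(1)\rangle
  =\pm\langle\sigma(\mu),R_{\bT^*}^\bM(1)\rangle,$$
with signs independent of $\bT^*$. So $(J_s\psi)^\un=\pm\sigma(\mu)^\un\ne0$.

By (J1), (B2) and~\eqref{eq:tori}, Lemma~\ref{lem:orbit} applies to $\tchi$. Thus
$\sR_\tbL^\tbG(\tchi)$ is $m$ times the orbit sum of some character, which we may
take to be $J_s^{-1}(\nu)\in\cE(\tilde L,s)$. By (J3) we get
$J_s\psi=m\,\sigma(\nu)$. Lemma~\ref{lem:twins} now proves the first assertion.

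Let $\xi=\hat z\in X'$ with $z\in\bZ(\tbG^*)^F$, say $\tla\hat z={}^w\tla$.
Comparing Lusztig series, we can represent $w$ by some
$n\in\norm_{\tilde G^*}(\tbL^*)$ with $nsn^{-1}=sz$. Then $n$ normalises $\bC$
and $\bM$, and it fixes $\mu$ by (J2) and (J3). So it fixes $\rho$ by (B2). Hence
$$J_{sz}(\tchi)={}^nJ_s(\tchi)=\rho=J_{sz}(\tchi\hat z),$$
and $\tchi\hat z=\tchi$.
\end{proof}

We now pass from $\tilde G$ to $G$, along the lines of \cite{Ge93}.

\begin{prop}   \label{prop:disc}
 Under the assumption of Proposition~\ref{prop:conn} the following hold.
 \begin{enumerate}[\rm(a)]
  \item The integers $\langle\chi,R_\bL^\bG(\la)\rangle$, for
   $\chi\in\cE(G,\ell')$, have greatest common divisor~$1$.
  \item $W_{\tilde G}(\tbL,\tla)$ is a normal subgroup of $W_G(\bL,\la)$ with
   abelian quotient.
 \end{enumerate}
\end{prop}

\begin{proof}
Restriction from $\tilde G$ to $G$ and from $\tilde L$ to $L$ is multiplicity free
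\cite{Lu88}, and it commutes with Lusztig restriction. Write
$\tchi|_G=\chi_1+\cdots+\chi_k$, and let $\Lambda$ be the set of constituents of
$\tla|_L$. Then $k$ and $|\Lambda|$ are the orders of the stabilisers in $X$ of
$\tchi$ and $\tla$, respectively. In particular $k\ge|X'|$.

Exactly $|X'|/|\Lambda|$ of the $N$-conjugates of $\tla$ restrict to $\tla|_L$.
The restrictions of the others are orthogonal to $\tla|_L$. So
Proposition~\ref{prop:conn} gives
$$\langle\sR_\bL^\bG(\tchi|_G),\tla|_L\rangle=\pm|X'|.$$
Since $\tilde G=G\tilde L$, the group $\tilde L$ permutes the $\chi_i$
transitively. Hence all $k$ of them contribute the same integer to the left hand
side. It follows that
\begin{equation}   \label{eq:one}
  \sum_{\la'\in\Lambda}\langle\sR_\bL^\bG(\chi_1),\la'\rangle=\pm1.
\end{equation}
Conjugation by $\tilde L$ shows that each summand equals
$\langle\chi_i,R_\bL^\bG(\la)\rangle$ for some $i$. This proves~(a).

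The group $W_{\tilde G}(\tbL,\tla)$ acts on $\Lambda$. As $[N,\tilde L]\le L$, this
action commutes with the transitive action of $\tilde L$, so all its orbits have
the same length. By Remark~\ref{rem:indep} the summands in~\eqref{eq:one} are
constant on orbits, so this length is~$1$. Thus
$W_{\tilde G}(\tbL,\tla)\le W_G(\bL,\la)$. For $w\in W_G(\bL,\la)$ we have
${}^w\tla=\tla\xi_w$ with $\xi_w\in X$. Since $N$ acts trivially on $X$, the map
$w\mapsto\xi_w$ is a homomorphism to the quotient of $X$ by the stabiliser
of~$\tla$. Its kernel is $W_{\tilde G}(\tbL,\tla)$, which proves~(b).
\end{proof}

\begin{thm}   \label{thm:large}
 Let $\ell$ be large, $\bL$ a $d$-split Levi subgroup and $\la\in\cE(L,\ell')$ of
 central $\ell$-defect. Then $\la$ extends to $\norm_G(\bL,\la)$.
\end{thm}

\begin{proof}
First assume that all simple components of $\bM$ are of type $A$, $B$, $C$ or $D$.
By Theorem~\ref{thm:abelian} and Proposition~\ref{prop:disc}(a), $\alpha_\la$ is
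trivial on all abelian subgroups of $W_G(\bL,\la)$. By~\eqref{eq:weyl}, (B1) and
Proposition~\ref{prop:disc}(b), Lemma~\ref{lem:bog} applies to
$W_G(\bL,\la)\le\GL(V)$. So $\alpha_\la=1$.

Now let $\bM$, and hence $\bL$, have a component of exceptional type. We may
assume that $W_G(\bL,\la)$ is not cyclic. As it acts faithfully on $V$ and
centralises $\bZ(\tbG^*)$, the semisimple ranks of $\bL$ and $\bG$ differ by at
least~$2$. This forces $\bG$ to be of type $E_8$ and $\bL$ of type $E_6$. Then
$\tbG=\bG$ and $\bM=\bL^*$, and $W_G(\bL)$ is contained in a dihedral group of
order~$12$. So $s\in\bZ(\bL^*)$ and $\la=\hat s\la_1$, with $\hat s$ linear and
$\la_1$ unipotent and $d$-cuspidal. The group $W_G(\bL,\la)$ fixes the Lusztig
series of $\la$, hence fixes $\hat s$ and $\la_1$.

By \cite[Thm~3.2]{BMM93}, $R_\bL^\bG(\la_1)$ has a constituent of multiplicity
$\pm1$. The same is true for $R_\bL^\bG(\hat s)$. Indeed, $\hat s$ is the average
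of the $R_\bT^\bL(s)$ over the Weyl group of $\bL$, so $J_s^{-1}(1_C)$ is such a
constituent by (J1). Any Sylow subgroup $U$ of $W_G(\bL,\la)$ is abelian. By
Theorem~\ref{thm:abelian} both $\hat s$ and $\la_1$ extend to $\tilde U$, and hence
so does $\la$. Therefore $\alpha_\la=1$.
\end{proof}

\subsection{Descent to arbitrary fields}   \label{subsec:descent}

Now let $q$ and $d$ be arbitrary. Call $\la\in\Irr(L)$ \emph{weakly $d$-cuspidal}
if $\sR_\bT^\bL(\la)=0$ for all $F$-stable maximal tori $\bT\le\bL$ with
$\bT_d\not\le\bZ(\bL)$. This is the uniform criterion of \cite[\S1]{CE99}. Such a
torus lies in the proper $d$-split Levi subgroup $\cent_\bL(\bT_d)$ of $\bL$. So
$d$-cuspidal characters are weakly $d$-cuspidal, and Theorem~\ref{thm:main} is a
special case of:

\begin{thm}   \label{thm:weak}
 Let $\bL$ be a $d$-split Levi subgroup of $(\bG,F)$ and let $\la\in\Irr(L)$ be
 weakly $d$-cuspidal. Then $\la$ extends to $\norm_G(\bL,\la)$.
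\end{thm}

\begin{proof}
Choose a prime $r>\max\{|\hat W|,d,6\}$ that does not divide $|G|$. Put
$F':=F^r$, and denote groups of $F'$-fixed points by $G'$, $L'$, $T'$ and so on.
For any $F$-stable closed subgroup $\bK\le\bG$, the map $F$ induces an
automorphism of $K'$ of order dividing $r$ with fixed points $K$. So
$|K'|\equiv|K|\pmod r$, and in particular $r\nmid|G'|$.

Raising to the $r$th power is a bijection of $\hat W$ that preserves the orders of
all eigenvalues. Therefore an $F$-stable torus has the same Sylow $d$-torus for
$F$ and for $F'$, and $\bL$ is $d$-split for $F'$. For the same reason every
$F'$-stable maximal torus of $\bL$ is $L'$-conjugate to an $F$-stable one.

Let $\ell$ be a Zsigmondy prime divisor of $q^{rd}-1$. Then $q^r$ has order $d$
modulo~$\ell$. Also $\ell>r$, so $\ell$ is large for $(\bG,F')$. Since $rd$ does
not divide $|\hat W|$, the prime $\ell$ does not divide $|T|$ for any $F$-stable
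maximal torus $\bT$.

By the Glauberman correspondence \cite[Thms~13.1 and~13.14]{Is76} there is a
unique $F$-invariant $\la'\in\Irr(L')$ such that
$$\la'|_L\equiv\eps\la\pmod{r\,\ZZ\Irr(L)}\qquad\text{for some sign $\eps$}.$$
We show that Theorem~\ref{thm:large} applies to $\la'$.

Let $\bT\le\bL$ be an $F$-stable maximal torus, and let
$\psi=\sum_\theta m_\theta\theta$ be the Lusztig restriction of $\la'$ to $T'$. The
characters $\theta$ with $m_\theta\ne0$ are geometrically conjugate, so there are
at most $|W|<r$ of them. As $\psi$ is $F$-invariant, each of them is fixed by $F$.
Moreover $m_\theta^2\le|W|$ by the scalar product formula for Deligne--Lusztig
characters. By coprime action, restriction is an isomorphism from the group of
$F$-fixed characters of $T'$ onto $\Irr(T)$. So these $\theta$ have order prime
to~$\ell$. Since $\psi\ne0$ for some $\bT$, we obtain $\la'\in\cE(L',\ell')$.

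For $t\in T$ and $\bK:=\cent_\bL^\circ(t)$, the character formula
\cite[Prop.~12.2]{DM91} reads
\begin{equation}   \label{eq:green}
  \psi(t)=\frac{|T'|}{|K'|}\sum_{u\in K'\text{ unipotent}}
   Q_{\bT,F'}^\bK(u)\,\la'(tu),
\end{equation}
where $Q_{\bT,F'}^\bK$ is the Green function. The summands are constant on the
orbits of $F$, so modulo $r$ only the elements $u\in K$ contribute. For these,
Geck's theorem \cite{Ge20} states that
$$Q_{\bT,F'}^\bK(u)\equiv Q_{\bT,F}^\bK(u)\pmod r,$$
as $r\nmid|K'|$. Comparing with the same formula for $F$, we find
$\psi|_T\equiv\eps\,\sR_\bT^\bL(\la)$ modulo~$r$, in the ring of algebraic integers
localised at the integers prime to $r$. If $\bT_d\not\le\bZ(\bL)$, the right hand
side is zero. Since $r\nmid|T|$, all $m_\theta$ are then divisible by $r$, and so
they vanish. Thus $\la'$ is weakly $d$-cuspidal for~$F'$.

The regular character of $L'$ is uniform \cite[Prop.~7.5]{DL76}. Explicitly, if
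$W_\bL$ is the Weyl group of $\bL$ and $\bT_w$ is an $F'$-stable maximal torus of
type $w$, then
$$\la'(1)=\frac1{|W_\bL|}\sum_{w\in W_\bL}\ \sum_{\theta\in\Irr(T_w')}
   \pm|L':T_w'|_{p'}\,\langle\la',R_{\bT_w}^\bL(\theta)\rangle.$$
In each non-zero term we have $(\bT_w)_d=\bZ^\circ(\bL)_d$. So by (L1) and (L3),
$\la'(1)$ is divisible by $|L':\bZ(\bL)^{F'}|_\ell$. That is, $\la'$ has central
$\ell$-defect.

Put $I:=\norm_G(\bL,\la)$ and $I':=L'I$, an $F$-stable group with fixed
points~$I$. By uniqueness $\la'$ is $I'$-invariant, so it extends to $I'$ by
Theorem~\ref{thm:large}. The number of extensions is at most $|I':L'|\le|W|<r$,
hence each of them is $F$-invariant. Let $\xi\in\Irr(I)$ be the Glauberman
correspondent of one of them. Then $\xi|_L\equiv\pm\la\pmod r$. As $\la$ is
$I$-invariant, this means $\xi|_L=k\la$ with $k\equiv\pm1\pmod r$. Since
$k^2\le|I:L|<r$, we get $k=1$.
\end{proof}

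\subsection{Blocks}   \label{subsec:blocks}

\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
Let $(D,b)$ be a maximal $B$-Brauer pair and $d$ the order of $q$ modulo~$\ell$.
By (L1) and (L2), $D$ is abelian and $\bL:=\cent_\bG(D)$ is $d$-split. The block
$b$ of $L$ has defect group $D$, so $D=\bZ(\bL)^F_\ell$. Every block of $L$ meets
$\cE(L,\ell')$ \cite[Thm~9.12]{CE04}. A character $\la\in\cE(L,\ell')$ in $b$ is
trivial on $D$, so it is the canonical character of $b$. In particular $\la$
vanishes on all elements whose $\ell$-part does not lie in $D$, and
$\norm_G(D,b)=\norm_G(\bL,\la)$.

Let $\bT\le\bL$ be an $F$-stable maximal torus with $\bT_d\not\le\bZ(\bL)$. Then
there is an $\ell$-element $x\in T\setminus D$. All constituents of
$\sR_\bT^\bL(\la)$ have order prime to~$\ell$. So its value at $t\in T$ equals its
value at $xt_{\ell'}$, which is zero by the character formula~\eqref{eq:green}
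for $F$ and $\la$. Thus $\la$ is weakly $d$-cuspidal, and $\alpha_\la=1$ by
Theorem~\ref{thm:weak}.

By K\"ulshammer's theorem \cite{Ku85}, the Brauer correspondent of $B$ is Morita
equivalent to the group algebra of $D\rtimes E$ twisted by the obstruction class
of the canonical character, or by its inverse, according to conventions. This
class is $\alpha_\la$, so the claim follows.
\end{proof}

\end{document}
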